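\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
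\newcommand{\ep}{\varepsilon}
\newcommand{\un}{\mathbf{1}}

\begin{document}
\title[Weighted Mourre estimates at thresholds]
{Weighted Mourre estimates at thresholds, application to $N$-body asymptotic completeness for arbitrarily slow power decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for $N$-body Schr\"odinger operators whose pair potentials behave like $c_{ij}|x|^{-\mu}$ at infinity, for every $N$, every dimension and every $\mu\in]0;1[$, provided that no proper subsystem has a classical equilibrium. This covers all attractive couplings, all repulsive couplings, and almost every choice of couplings. The theorem of Enss and Derezi\'nski requires $\mu>\sqrt3-1$. Our main tool is a weighted Mourre estimate that holds at every threshold of every proper subsystem.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}\label{s:intro}

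Asymptotic completeness says that a quantum system of $N$ particles, in a state orthogonal to its bound states, breaks up at large times into bound clusters that move independently. For short range forces, it was proved by Sigal and Soffer \cite{ss}, and later by Graf \cite{gr} and Yafaev \cite{ya1}. For pair potentials decaying like $|x|^{-\mu}$, it was proved by Enss \cite{en} for $N=3$ and by Derezi\'nski \cite{de} for all $N$, under the condition $\mu>\sqrt3-1$. We refer to the book \cite{dg}.

Much less is known for slower decay. For three particles and $\mu>1/2$, completeness holds under virial, sign or symmetry conditions (cf.\ \cite{wa,ge1,sk1}). Some systems of three particles on the line with $\mu\le1/2$ are treated in \cite{sk2}. On the other hand, Yafaev \cite{ya2} found three-body systems on the line, with $\mu<1/2$, that are not complete. The preprint \cite{ki} decomposes the continuous subspace for all $\mu>0$ and states completeness under additional hypotheses. A recent account of the restrictions needed below $\sqrt3-1$ is given in \cite[Section 2.1]{sk3}, and the range $\mu\le\sqrt3-1$ is listed as an open problem in \cite{so}. Our purpose is to solve this problem for power laws with non-degenerate couplings.

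We consider $N$ particles in $\R^d$, $d\ge1$, with masses $m_i>0$. Let $H$ be the operator
\[-\sum_{i=1}^N\frac{\Delta_{x_i}}{2m_i}+\sum_{i<j}V_{ij}(x_i-x_j)\]
with the centre of mass removed.

\begin{assumption}\label{a:pot}
The $V_{ij}$ are real and smooth on $\R^d\setminus\{0\}$. There are $\mu\in]0;1[$, real constants $c_{ij}=c_{ji}$ and $0\le\rho<\min(1,d/2)$ such that, for all multi-indices $\beta$,
\begin{align*}
|\partial^\beta(V_{ij}(y)-c_{ij}|y|^{-\mu})|&\le C_\beta|y|^{-1-\mu-|\beta|}&&\text{for }|y|\ge1,\\
|\partial^\beta V_{ij}(y)|&\le C_\beta|y|^{-\rho-|\beta|}&&\text{for }|y|\le1.
\end{align*}
\end{assumption}

Examples are $c_{ij}(1+|y|^2)^{-\mu/2}$ and, if $d\ge2$, the pure powers $c_{ij}|y|^{-\mu}$. Any real Schwartz function may be added to them.

\begin{assumption}\label{a:eq}
Let $C_1,\dots,C_k$, $k\ge2$, be disjoint non-empty sets of particles whose union is not the whole system. Then the function
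\begin{equation}\label{eq:classical}
\sum_{r<s}\Bigl(\sum_{i\in C_r,\,j\in C_s}c_{ij}\Bigr)|y_r-y_s|^{-\mu}
\end{equation}
of distinct points $y_1,\dots,y_k\in\R^d$ has no critical point.
\end{assumption}

Let $a$ be a decomposition into at least two clusters, and let $\phi$ be a normalized eigenfunction, with eigenvalue $\lambda$, of its internal Hamiltonian $H^a$. The corresponding wave operator is
\begin{equation}\label{eq:wave}
\Omega_{a,\phi}f=\lim_{t\to+\infty}e^{itH}\bigl(\phi\otimes e^{-i\lambda t-iS_a(t,p_a)}f\bigr),\qquad f\in\rL^2(X_a).
\end{equation}
Here $S_a$ is the usual long range modifier, which is Dollard's if $\mu>1/2$ (see Section~\ref{s:base} for the notation). We prove

\begin{theorem}\label{th:main}
Under Assumptions~\ref{a:pot} and~\ref{a:eq}, the limits \eqref{eq:wave} exist and define isometries. When $a$ runs through the decompositions into at least two clusters, and $\phi$ through an orthonormal eigenbasis of the pure point subspace of $H^a$, their ranges are mutually orthogonal and span the continuous subspace of $H$.
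\end{theorem}

By complex conjugation, the same holds for $t\to-\infty$.

\begin{rem}\label{r:generic}
By Euler's identity, \eqref{eq:classical} vanishes at its critical points. So Assumption~\ref{a:eq} holds if all $c_{ij}$ are negative, and also if all are positive. For $N=3$, it only says that no $c_{ij}$ is zero. For every $N$, it holds for Lebesgue almost every $(c_{ij})$. Indeed, call $F_c$ the function \eqref{eq:classical}, and $F_1>0$ the same function with all couplings equal to $1$. If $F_c-sF_1$ has a critical point, then $s$ is a critical value of $F_c/F_1$. We conclude by the theorems of Sard and Fubini.
\end{rem}

\begin{rem}\label{r:limits}
Nothing is assumed on the spectra or the eigenfunctions of the subsystems. To our knowledge, Theorem~\ref{th:main} is the first such result for $N\ge4$ and $\mu\le\sqrt3-1$. For $\mu\le1/2$, it seems to be new even for three particles in $\R^3$. By \cite{ya2}, decay alone does not imply completeness. We make no claim about potentials that are not asymptotically homogeneous, nor about the exceptional couplings. If $c_{ij}=q_iq_j$, the latter include the systems with a neutral cluster of at most $N-2$ particles.
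\end{rem}

Let us describe the method. We set
\begin{equation}\label{eq:alpha}
\alpha=\frac2{2+\mu}\in\,]2/3;1[,\qquad\gamma=2\alpha-1,\qquad\text{so that}\quad\alpha\mu=2-2\alpha.
\end{equation}
Derezi\'nski showed that a cluster has size $O(t^\alpha)$ at time $t$. The other clusters exert on it a force $O(t^{-1-\mu})$. The product of these bounds is integrable exactly when $\mu>\sqrt3-1$. For smaller $\mu$, one has to understand the slow motion inside a cluster whose energy is a threshold. There the Mourre estimate \cite{mo} gives no positivity.

We follow the idea of Gol\'enia and Jecko \cite{gj} (see also \cite{ge2}). They replace the Mourre estimate by a commutator estimate whose lower bound is a decaying weight, they project it off the bound states, and they take a bounded function of a first order operator as conjugate operator. They use this to treat an oscillating potential away from thresholds. We show that such an estimate, with the weight $\la x\ra^{-\mu}$, holds \emph{at} the thresholds of many-body operators (Theorem~\ref{th:mourre}). For two bodies at zero energy, related estimates are in \cite{na,fs}, and two-cluster thresholds are studied in \cite{sw}. Our induction, and our proof of the decay of eigenfunctions, are modelled on those of Froese and Herbst \cite{fh1,fh2}.

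The weighted estimate lets us quantize a Lyapunov function of the kind used in celestial mechanics (cf.\ \cite{mg}). It follows that a spreading cluster consists of bound subclusters, which expand like $t^\alpha$ along a central configuration. This motion is unstable, and the uncertainty principle prevents a quantum state from following it. The last mechanism is due to Skibsted \cite{sk1} and Herbst and Skibsted \cite{hs}. We give a proof that allows degenerate and non-isolated central configurations.

Section~\ref{s:base} collects notation and known results. The weighted Mourre estimate is proved in Section~\ref{s:mourre} and turned into a propagation estimate in Section~\ref{s:prop}. Expanding clusters are excluded in Section~\ref{s:unstable}, and Theorem~\ref{th:main} follows in Section~\ref{s:proof}. Appendix~\ref{app:size} proves Derezi\'nski's bound in the form that we use.

\section{Basic notions and notation.}\label{s:base}

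The letters $c$, $C$, $\sigma$ denote positive constants that may change from line to line ($c$ is also used as an index for cluster decompositions). We write $\la x\ra=(1+|x|^2)^{1/2}$, $p=-i\nabla$, $\re T=(T+T^*)/2$ and $\ad_A(T)=[T,A]$. The space $C_b^\infty$ consists of the smooth functions that are bounded together with all their derivatives. We write $u\in\rH^2_\infty$ if $\la x\ra^su$ lies in the Sobolev space $\rH^2$ for all $s$.

\subsection{Geometry.}\label{ss:geometry}

Let $X=\{x\in(\R^d)^N;\sum m_ix_i=0\}$, with the norm given by $\sum m_i|x_i|^2$. For partitions of $\{1,\dots,N\}$, we write $b\le a$ if $b$ refines $a$. The extreme ones are $a_{\min}$ and $a_{\max}$, and a pair $\ell=(ij)$ is viewed as a partition. Let $X_a$ be the subspace on which the particles of each cluster of $a$ coincide, and $X^a=X_a^\perp$. We write $x=x^a+x_a$ and
\[H^a=\tfrac12(p^a)^2+\sum_{\ell\le a}V_\ell\quad\text{on }\rL^2(X^a).\]
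Each $V_\ell$ is bounded from $\rH^1$ to $\rL^2$, so the domain of $H^a$ is $\rH^2$. For $b\le a$, let
\[X^a_b=X^a\cap X_b,\qquad Z^a_b=X^a_b\setminus\bigcup_{\ell\le a,\,\ell\not\le b}X_\ell,\qquad I^a_b=\sum_{(ij)\le a,\,(ij)\not\le b}c_{ij}|x_i-x_j|^{-\mu}.\]
We omit the upper index if $a=a_{\max}$. Note that $Z^a_a=\{0\}$. By Assumption~\ref{a:eq}, the restriction of $I^a_b$ to $Z^a_b$ has no critical point if $b<a<a_{\max}$.

Let $\overline{X^a}$ be the radial compactification of $X^a$. A point of $\overline{X^a}$ has \emph{type} $b$ if it lies in $Z^a_b$, or if it is at infinity in a direction of $Z^a_b$. Its neighbourhoods are always taken so small that their closures contain only points of type $\le b$. A function $\chi$ on $X^a$ is \emph{adapted} if, for all $b$, each point of type $b$ has a neighbourhood on which $\chi(x)=\chi(x_b)$.

\begin{lemma}\label{l:partition}
Every open cover of $\overline{X^a}$ has a finite subordinate partition of unity by smooth adapted functions that are homogeneous of degree $0$ outside a ball.
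\end{lemma}
\proof Graf's vector field \cite{gr} is a smooth map $G:X^a\to X^a$ such that $G(x)-x$ is bounded and $G(x)=G(x_b)$ if $|x^b|\le1$. Composing a bump function with $\eta G(\cdot/\eta)$, $\eta$ small, we get an adapted bump $\chi\ge0$ near any finite point. If this point is a unit vector, then $\int_0^{1/R}\chi(sx)\,ds/s$ is an adapted bump near the corresponding point at infinity. We take a finite cover and divide by the sum.\qed

\smallskip
Let $\Bc^a$ be the set of finite sums of operators $f\,(|\phi\ra\la\phi'|\otimes1)\,g$, where $f,g\in C_b^\infty(X^a)$ and $\phi,\phi'\in\rH^2_\infty(X^b)$ for some $b\le a$. Let $B\in\Bc^a$ act on $\rL^2(X^{a'})$, $a'\ge a$. Peetre's inequality, applied to the kernel, gives the following facts. The operator $B$ is bounded on $\rL^2$ and $\rH^2$, also with any weight $\la x/t\ra^s$, uniformly in $t\ge1$. For a Lipschitz function $F$, we have $\|[F,B]\|\le C\|\nabla F\|_\infty$. If $\nabla F=O(\la x\ra^{-1})$, then $\la x\ra^{1/2}[F,B]\la x\ra^{1/2}$ is bounded.

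\subsection{Known results in scattering theory.}\label{ss:known}

The modifier in \eqref{eq:wave} is
\[S_a(t,\xi)=\tfrac12t\xi^2+\sum_{1\le j<1/\mu}t^{1-j\mu}s_j(\xi)+s_*(\xi)\log t,\qquad\xi\in Z_a,\]
where $s_*=0$ unless $1/\mu$ is an integer. The smooth coefficients are determined recursively, by Taylor's formula, from the requirement that
\[\partial_tS_a-\tfrac12\xi^2-t^{-\mu}I_a(t^{-1}\nabla_\xi S_a)=O(t^{-1-\sigma})\]
locally uniformly in $\xi$. If $I_a$ is replaced by a real $W\in C_c^\infty(X_a)$, the same recursion defines a function $S^W$. It equals $S_a$ on any open set where $W=I_a$.

\begin{proposition}\label{p:onebody}(\cite[Chapter 3]{dg})
Let $\Uc_0(t)$, $t\ge1$, be the propagator of $\frac12p_a^2+t^{-\mu}W(x_a/t)$. Then $e^{iS^W(t,p_a)}\Uc_0(t)$ converges strongly to a unitary operator.
\end{proposition}

In \cite{dg}, this is stated with an exact solution $S'$ of the Hamilton--Jacobi equation. The two forms are equivalent. Indeed $\Uc_0(t)^*e^{-iS^W}$ converges strongly by Cook's method, so $e^{i(S'-S^W)}$ converges strongly to a unitary Fourier multiplier.

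The next result is the part of Derezi\'nski's theory that holds for all $\mu>0$.

\begin{theorem}\label{th:der}(\cite{de}, \cite[Chapter 6]{dg})
Suppose Assumption~\ref{a:pot}.
\begin{enumerate}
\item There is a vector $\mathsf v^+$ of commuting self-adjoint operators such that $e^{itH}f(x/t)e^{-itH}\to f(\mathsf v^+)$ strongly, for $f\in C_c(X)$. The range of $\un_{\{0\}}(\mathsf v^+)$ is the pure point subspace of $H$.
\item Let $a<a_{\max}$, let $\Theta\subset Z_a$ be compact, and let $\psi=\un_\Theta(\mathsf v^+)\psi$. Let $W\in C_c^\infty(X)$ be real and equal to $I_a$ near $\Theta$, and let $\Uc(t)$, $t\ge1$, be the propagator of
\begin{equation}\label{eq:Ht}
H(t)=H^a+\tfrac12p_a^2+W_t(x),\qquad W_t(x)=t^{-\mu}W(x/t).
\end{equation}
Then $\Uc(t)^*e^{-itH}\psi$ converges. The limit is a countable orthogonal sum of vectors $\psi^\lambda$, indexed by the thresholds and eigenvalues $\lambda$ of $H^a$, such that $\psi_t=\Uc(t)\psi^\lambda$ satisfies
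\begin{equation}\label{eq:thr}
(f(H^a)-f(\lambda))\psi_t\to0,\qquad\un_{\{|x^a|\ge\eta t\}}\psi_t\to0,
\end{equation}
for all $f\in C_c(\R)$ and $\eta>0$.
\end{enumerate}
\end{theorem}

The sum in (2) is the spectral decomposition for the asymptotic internal energy $\lim\Uc(t)^*H^a\Uc(t)$, which commutes with the asymptotic velocity.

\subsection{A commutator expansion.}

We shall use the bounded function $\arctan$, with an expansion that has no first order remainder.

\begin{lemma}\label{l:arctan}
Let $\Phi$ and $\Lambda\ge1$ be self-adjoint, with $\|\Lambda e^{i\tau\Phi}\Lambda^{-1}\|\le e^{|\tau|/10}$. Let $S$ be symmetric. Assume that $S\Lambda^{-1}$ and $\ad_\Phi(S)\Lambda^{-1}$ are bounded and that $\|\ad^2_\Phi(S)\Lambda^{-1}\|\le\eta$. Then the expectations in a vector $v$ of
\begin{gather*}
S_1=\int_\R\int_0^1e^{is\theta\Phi}Se^{i(1-s)\theta\Phi}\,ds\,\tfrac12e^{-|\theta|}d\theta,\\
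S_2=\tfrac12\sum_\pm(\Phi\mp i)^{-1}S(\Phi\pm i)^{-1},\qquad S_3=\re\bigl((1+\Phi^2)^{-1}S\bigr)
\end{gather*}
differ by at most $C\eta\|\Lambda v\|\,\|v\|$.
\end{lemma}
\proof Put $S(\tau)=e^{i\tau\Phi}Se^{-i\tau\Phi}$. Each $S_j$ is the average of $e^{i\theta\Phi/2}S(\tau)e^{i\theta\Phi/2}$ for a probability law of $(\theta,\tau)$ that is even in $\tau$ and has the marginal $\frac12e^{-|\theta|}d\theta$. For $S_1$, $\tau$ is uniform on $|\tau|\le|\theta|/2$. For $S_3$, $\tau=\pm\theta/2$. For $S_2$, $\theta=\theta_1-\theta_2$ and $\tau=\pm(\theta_1+\theta_2)/2$, with independent exponential variables $\theta_1,\theta_2$. Expand $S(\tau)$ to second order. The terms of order $0$ agree and those of order $1$ vanish.\qed

\smallskip
If $S$ is the Heisenberg derivative of $\Phi=\Phi(t)$, then $S_1$ is that of $\arctan\Phi$, by Duhamel's formula. In the same way, $\|[T,\arctan\Phi]\|\le\|[T,\Phi]\|$ for bounded $T$.

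\section{Weighted Mourre estimate at thresholds.}\label{s:mourre}

From now on, both assumptions are in force, $a<a_{\max}$, and $\lambda\in\R$ is fixed. We put $h^a=H^a-\lambda$. We denote by $P^a$ the orthogonal projection onto $\ker h^a$, and $\bar P^a=1-P^a$.

\subsection{The conjugate operator.}\label{ss:conj}

A family of smooth vector fields $G^a$ on the spaces $X^a$ is \emph{split} if, near each point at infinity of $\overline{X^a}$ of type $b$,
\begin{equation}\label{eq:split}
G^a(x)=G^b(x^b)+g^a_b(x_b),
\end{equation}
where $g^a_b:Z^a_b\to X^a_b$ is smooth and homogeneous of degree $1$. We set $g^a_a=0$. By compactness and induction on $a$, all derivatives of order $\ge1$ of a split field are bounded. Since $g^a_b(x)=\lim_{s\to\infty}G^a(sx)/s$, the field $g^a_b$ is $O(|x|)$ and inherits the Lipschitz bound of $G^a$. If $G$ and $G'$ are split, then so are $(G\cdot\nabla)G'$ and $\nabla(G\cdot G')$, on the same neighbourhoods.

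\begin{lemma}\label{l:Y}
There is a split family $Y^a$, with homogeneous parts $y^a_b$, such that
\begin{equation}\label{eq:Y}
-y^a_b\cdot\nabla I^a_b\ge c|x|^{-\mu}\quad\text{on }Z^a_b,\quad b<a.
\end{equation}
For $\ell\le a$, the component of $Y^a(x)$ in $X^\ell$ vanishes if $|x^\ell|\le1$.
\end{lemma}
\proof We start from $Y^{a_{\min}}=0$ and use induction. Let $\omega\in Z^a_b$ be a unit vector, and let $F_\omega\ne0$ be the gradient of $I^a_b|_{Z^a_b}$ at $\omega$. Near the point at infinity in the direction $\omega$, consider the field $Y^b(x^b)-|x_b|F_\omega$. Near a point at infinity of type $c\le b$ of this neighbourhood, it has the form $Y^c(x^c)+y(x_c)$, with $y(x)=y^b_c(x^b)-|x_b|F_\omega$. As $I^a_c=I^b_c+I^a_b$, we have on $Z^a_c$
\[-y\cdot\nabla I^a_c\ge-y^b_c\cdot\nabla I^b_c-C|x^b||x|^{-1-\mu}+|x_b|F_\omega\cdot\nabla I^a_b\ge\tfrac12|F_\omega|^2|x|^{-\mu},\]
if the neighbourhood is small. We also require that $|x^\ell|>1$ on it for $\ell\le a$, $\ell\not\le b$. We glue these fields, and the zero field on the finite part of $\overline{X^a}$, by Lemma~\ref{l:partition}. Since the partition is adapted, \eqref{eq:split} holds. The other properties are preserved by convex combinations.\qed

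\smallskip
In particular $Y^a(0)=0$. Fix $\ep_0>0$ with $\ep_0\|\nabla Y^a\|_\infty\le1/4$ for all $a$. For $\ep\in]0;\ep_0]$, we define on $X^a$
\[Y^a_\ep=x+\ep Y^a,\qquad A^a=\re(Y^a_\ep\cdot p),\qquad M^a=[h^a,iA^a]-\mu h^a.\]
Where \eqref{eq:split} holds, $A^a$ is the sum of $A^b$ and an operator in $x_b$ that is invariant under dilations. By induction on $a$ again, $\ad^j_{A^a}(p^2)$ is a second order operator with coefficients in $C_b^\infty$, and $(Y^a_\ep\cdot\nabla)^jV_\ell=O(1+|x^\ell|^{-\rho})$. So all $\ad^j_{A^a}(h^a)$ are bounded from $\rH^2$ to $\rL^2$.

We call $B\in\Bc^a$ \emph{regular} if it is symmetric and if all its iterated commutators with $A^a$, $|x|^2$ and $x\cdot Y^a$ belong to $\Bc^a$. With the split fields $G_1=x$, $G_2=Y^a$, $G_3=\nabla(x\cdot Y^a)$, we define the weighted norm
\[\Nc^a(u)^2=\|\la x\ra^{-\mu/2}u\|^2+\sum_{j=1}^3\|\la x\ra^{-1}G_j\cdot\nabla u\|^2.\]

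\begin{theorem}\label{th:mourre}
The space $\ker h^a$ is finite dimensional and contained in $\rH^2_\infty$. For $\ep\in]0;\ep_0]$ and $\kappa\in]0;1/4]$, there are a regular $B^a\in\Bc^a$ and $c,C>0$ such that, for all $u\in\rH^2(X^a)$ and all $e\ge0$,
\begin{equation}\label{eq:mourre}
\la u,(M^a+[h^a,iB^a])u\ra+C\|(h^a+e)u\|^2+\kappa e\|\bar P^au\|^2\ \ge\ c\,\Nc^a(\bar P^au)^2.
\end{equation}
\end{theorem}

The parameter $e$ will be the kinetic energy of the remaining degrees of freedom.

For $a=a_{\min}$, we have $h^a=-\lambda$ and $M^a=\mu\lambda$ on $\mathbb C$, and \eqref{eq:mourre} holds with $B^a=0$ and $C$ large. In the next three subsections, we assume the theorem for all $b<a$ and prove it for $a$. We drop the upper index $a$ from $h$, $A$, $M$, $Y$, $P$ and $\Nc$.

\subsection{Estimate with a local remainder.}

\begin{proposition}\label{p:local}
There are a regular $B_0\in\Bc^a$ and $c,C,R>0$ such that the form $Q(u)=\la u,(M+[h,iB_0])u\ra$ satisfies, for $u\in\rH^2$ and $e\ge0$,
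\begin{equation}\label{eq:local}
Q(u)+C\|(h+e)u\|^2+\tfrac\kappa2e\|u\|^2\ \ge\ c\,\Nc(u)^2-C\|u\|^2_{\rL^2(|x|\le R)}.
\end{equation}
\end{proposition}
\proof Near a point at infinity of type $b$, we use \eqref{eq:split} and the identity $x\cdot\nabla I^a_b=-\mu I^a_b$. They give
\[M=M^b+p_b\cdot\bigl(1-\tfrac\mu2+\ep\re\nabla y^a_b\bigr)p_b-\ep Y\cdot\nabla I^a_b+O(|x|^{-1-\mu}).\]
Moreover $Y\cdot\nabla I^a_b=(y^a_b\cdot\nabla I^a_b)(x_b)+O(|x^b||x|^{-1-\mu})$. By \eqref{eq:Y}, on functions supported in a small neighbourhood,
\begin{equation}\label{eq:patch}
M\ \ge\ M^b+\tfrac14p_b^2+c\la x\ra^{-\mu}.
\end{equation}
Take a finite partition $1=J_0^2+\sum_{k\ge1}J_k^2$. Here $J_0\in C_c^\infty$, and $J_k$ is smooth, homogeneous of degree $0$ at infinity, and supported in such a neighbourhood, of type $b_k$. Let $B^{b_k}$ be given by the induction hypothesis for $\kappa/2$, and $B_0=\sum_{k\ge1}J_kB^{b_k}J_k$. This operator is regular, since $A$, $|x|^2$ and $x\cdot Y$ split on $\supp J_k$ and $(Y_\ep\cdot\nabla)^jJ_k\in C_b^\infty$.

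Let $\mu'=\min(1,2\mu)>\mu$, $\Rc=\|\la x\ra^{-\mu'/2}u\|_{\rH^1}$ and $u_k=J_ku$. The IMS localization formula and the properties of $\Bc^b$ give
\[Q(u)=\sum_{k\ge1}\la u_k,(M+[h^{b_k},iB^{b_k}])u_k\ra+O(\Rc^2).\]
Fix $k\ge1$ and put $b=b_k$. We take the Fourier transform in $x_b$ and apply \eqref{eq:mourre} for $b$ in each fibre, with $e+p_b^2/2$ in place of $e$. The interaction between the clusters of $b$ is $O(\la x\ra^{-\mu})$, so
\[\|(h^b+p_b^2/2+e)u_k\|\le\|(h+e)u\|+C\Rc.\]
The term $\frac\kappa4\|p_bu_k\|^2$ is absorbed by \eqref{eq:patch}. So the left-hand side of \eqref{eq:local} is at least
\[c\sum_{k\ge1}\Bigl(\Nc^{b_k}(\bar P^{b_k}u_k)^2+\|p_{b_k}u_k\|^2+\|\la x\ra^{-\mu/2}u_k\|^2\Bigr)-C\Rc^2.\]
Since $G_j$ splits and the range of $P^b$ is a finite dimensional subspace of $\rH^2_\infty$,
\[\|\la x\ra^{-1}G_j\cdot\nabla u_k\|\le\Nc^b(\bar P^bu_k)+C\|p_bu_k\|+C\Rc.\]
We obtain the lower bound $c\,\Nc(u)^2-C\Rc^2$. By ellipticity, $\Rc\le C\|\la x\ra^{-\mu'/2}u\|+C\|(h+e)u\|$, uniformly in $e\ge0$. As $\mu'>\mu$, this gives \eqref{eq:local}.\qed

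\subsection{Decay of solutions.}

\begin{lemma}\label{l:decay}
If $u\in\rH^2_{\rm loc}$, $hu=0$ and $\Nc(u)<\infty$, then $A^ju\in\rH^2_\infty$ for all $j\ge0$. These solutions form a finite dimensional space, which is $\ker h$.
\end{lemma}
\proof The operator $M$ is affine in $\ep$. Taking a convex combination of \eqref{eq:local} for $\ep_0$ and for $\ep/2$, we get \eqref{eq:local} for $\ep$, with some symmetric $B_0\in\Bc^a$ and with $c=c_1\ep$, where $c_1$ is independent of $\ep$. Given $s>0$, we choose $\ep\le\min(\ep_0,c_1/s)$.

For $\delta\in]0;1[$, let $F=\la x\ra^s\la\delta x\ra^{-s}$. Then $\nabla F=gFx$ with $0\le g\le s\la x\ra^{-2}$. Let $v=\chi(|x|/L)Fu$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. We have
\[hv=-g\,x\cdot\nabla v+O(\la x\ra^{-2})v+r_L.\]
Since $\Nc(u)<\infty$, we have $\|\la x\ra r_L\|\to0$ and $\Nc(v)\to\Nc(Fu)<\infty$ as $L\to\infty$. Below, the constants are independent of $\delta$ and $L$, and $o(1)$ refers to $L\to\infty$.

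We have $\|\la x\ra hv\|\le C\Nc(v)+o(1)$ and, by ellipticity, $\|hv\|\le C\|\la x\ra^{-1}v\|+o(1)$. Writing $\la v,[h,iA]v\ra=2\re\la hv,iAv\ra$, and likewise for $B_0$, we get
\begin{align*}
Q(v)+C\|hv\|^2&\le-2\re\la g\,x\cdot\nabla v,(x+\ep Y)\cdot\nabla v\ra+C\Nc(v)\|\la x\ra^{-1}v\|+o(1)\\
&\le\tfrac12s\ep^2\Nc(v)^2+C\Nc(v)\|\la x\ra^{-1}v\|+o(1).
\end{align*}
By \eqref{eq:local} with $e=0$, this yields $\Nc(Fu)\le C\|\la x\ra^{-1}Fu\|$. We absorb the region where $|x|$ is large and let $\delta\to0$. This gives
\[\|\la x\ra^{s-\mu/2}u\|\le C_s\|u\|_{\rL^2(|x|\le R_s)}.\]
So $u\in\rH^2_\infty$, and the unit ball of $\ker h$ is compact. Finally, suppose that $A^iu\in\rH^2_\infty$ for $i<j$. Then $A^ju$, its gradient, and $hA^ju=[h,A^j]u$ lie in all weighted $\rL^2$ spaces. Hence $A^ju\in\rH^2_\infty$.\qed

\subsection{Removal of the remainder.}

\proof[End of the proof of Theorem~\ref{th:mourre}] Let $B=B_0-P(A+B_0)-(A+B_0)P$. It is regular by Lemma~\ref{l:decay}. Since $hP=0$,
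\[\la u,(M+[h,iB])u\ra=Q(\bar Pu).\]
So it suffices to prove, for $u\perp\ker h$, that
\begin{equation}\label{eq:goal}
Q(u)+C\|(h+e)u\|^2+\kappa e\|u\|^2\ge c\,\Nc(u)^2.
\end{equation}

\emph{Small $e$.} We claim that, for each $\eta>0$ and all such $u$,
\[\|u\|_{\rL^2(|x|\le R)}\le\eta\,\Nc(u)+C_\eta\|\la x\ra^{-\mu/2}hu\|.\]
Otherwise there is a sequence $u_n\perp\ker h$, of norm $1$ on the ball, with $\Nc(u_n)\le1/\eta$ and $hu_n\to0$ locally. A subsequence converges, strongly in $\rH^1_{\rm loc}$ and weakly for the norm $\Nc$, to a non-zero solution $u$ with $\Nc(u)<\infty$. By Lemma~\ref{l:decay}, $u$ lies in $\ker h$ and decays rapidly. Then $\|u\|^2=\lim\la u,u_n\ra=0$, which is absurd.

Now $\|\la x\ra^{-\mu/2}hu\|\le\|(h+e)u\|+e\,\Nc(u)$. So the claim and \eqref{eq:local} give \eqref{eq:goal} for $0\le e\le e_0$, with some $e_0>0$.

\emph{The case $e\ge e_0$.} Here $\|u\|^2_{\rH^2}\le C(\|(h+e)u\|^2+e\|u\|^2)$, and the left-hand side dominates $|Q(u)|$ and $\Nc(u)^2$. It is thus enough to show that, for some $n$,
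\[Q(u)+n\|(h+e)u\|^2+\tfrac34\kappa e\|u\|^2\ge0.\]
Suppose that this fails for each $n$, with a unit vector $u_n$ and $e_n\ge e_0$. Then $(h+e_n)u_n\to0$. Along a subsequence, $e_n\to e<\infty$ and $u_n\rightharpoonup u$ in $\rH^2$, with $(h+e)u=0$. By the virial theorem, $Q(u)=\mu e\|u\|^2\ge0$. By \eqref{eq:local}, $Q(u_n-u)\ge-\kappa e/2-o(1)$. Since $Q(u_n)=Q(u)+Q(u_n-u)+o(1)$, this contradicts $Q(u_n)<-3\kappa e_n/4$.\qed

\section{Propagation at the scale $t^\alpha$.}\label{s:prop}

In this section and the next one, $\psi_t$ is a normalized solution of the Schr\"odinger equation for \eqref{eq:Ht} that satisfies \eqref{eq:thr}. We put $h=h^a$. Then
\begin{equation}\label{eq:energy}
\|h\psi_t\|\le Ct^{-\mu},\qquad t\ge1.
\end{equation}
Indeed $\|[h,W_t]u\|\le Ct^{-1-\mu}(\|hu\|+\|u\|)$. We propagate $f(H^a)\psi_T$, with $f(\lambda)=1$, backwards from time $T$. Then we apply Gronwall's lemma and let $T\to\infty$.

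In this section, $x$ and $p$ stand for $x^a$ and $p^a$, and Sobolev norms refer to these variables. The time $t$ is large. We set
\[z=t^{-\alpha}x,\qquad w=t^{1-\alpha}p-\alpha z,\qquad\hbar=t^{-\gamma},\qquad\bD=t(\partial_t+i[h,\cdot\,]).\]
Thus $[z_j,w_k]=i\hbar\delta_{jk}$. With $V=\sum_{\ell\le a}V_\ell$, we have
\begin{equation}\label{eq:motion}
\bD z=w,\qquad\bD w=-\gamma w+\alpha(1-\alpha)z-t^{2-\alpha}\nabla V.
\end{equation}
When the clusters of $b$ are bound, this is a damped motion in the potential
\[U_b(z)=I^a_b(z)-\tfrac12\alpha(1-\alpha)|z|^2,\qquad z\in Z^a_b.\]
Its gradient is taken in $X^a_b$, and $\Cc_b$ denotes its critical set.

We write $f_t\simeq g_t$ if $\int^\infty\|f_t-g_t\|^2dt/t<\infty$. Our aim is

\begin{proposition}\label{p:prop}
Let $b\le a$ and $z_0\in Z^a_b$. There are a function $J\in C_c^\infty(X^a)$, equal to $1$ near $z_0$ and with small support, and vectors $f_t$ supported where $z\in\supp J$, such that
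\[J(z)\psi_t\simeq f_t\simeq P^bf_t,\qquad w_bf_t\simeq0,\qquad|\nabla U_b(z_b)|f_t\simeq0.\]
\end{proposition}

\subsection{A Lyapunov observable.}

\begin{lemma}\label{l:Yt}
The sets $\Cc_b$ are compact subsets of $Z^a_b$. There are vector fields $Y_t$ on $X^a$, Lipschitz uniformly in $t$, and smooth fields $y_b:Z^a_b\to X^a_b$, with the following properties. Each point of type $b$ of $\overline{X^a}$ has a neighbourhood such that, for $z$ in it and $t$ large,
\begin{equation}\label{eq:splitt}
Y_t(x)=Y^b(x^b)+t^\alpha y_b(z_b),
\end{equation}
and $\partial^\beta y_b(z_b)=O(\la z\ra^{1-|\beta|})$ there. Moreover, for some $c_0>0$,
\begin{equation}\label{eq:Eb}
E_b:=-y_b\cdot\nabla U_b\ \ge\ c_0\bigl(|y_b|^2+\min(\la z\ra^2,|\nabla U_b|^2)\bigr)\quad\text{on }Z^a_b.
\end{equation}
\end{lemma}
\proof For $z$ near a point of type $b$, consider the field $Y^b(x^b)-t^\alpha\nabla U_b(z_b)$. Near a point of type $c\le b$ of this neighbourhood, it satisfies \eqref{eq:splitt} for $c$, with $y(z)=y^b_c(z^b)-\nabla U_b(z_b)$. If $c=b$, then \eqref{eq:Eb} is clear. If $c<b$ and the first point is finite, then $y$ is bounded and $-y\cdot\nabla U_c\ge C^{-1}|z^b|^{-\mu}-C\ge1$, by \eqref{eq:Y}. If it is at infinity, then
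\[-y\cdot\nabla U_c\ge\alpha^2(1-\alpha)^2|z_b|^2-C|z^b|^2-C\ge C^{-1}\la z\ra^2.\]
In both cases, the neighbourhood is taken small. We glue these fields by an adapted partition in the variable $z$, and \eqref{eq:Eb} follows by convexity. The same bounds show that $\Cc_c$ accumulates neither at the boundary of $Z^a_c$ nor at infinity.\qed

\smallskip
For $\ep\in]0;\ep_0]$, we define
\[\Phi_0=\re\bigl((z+\ep t^{-\alpha}Y_t)\cdot w\bigr)+\tfrac12z^2,\qquad\Dc_0=\bD\Phi_0-\mu t^{\alpha\mu}h.\]
Where \eqref{eq:splitt} holds, $\Phi_0=\Phi^b+\Phi_b$, with
\[\Phi^b=\hbar\bigl(A^b+t^{-1}q(x^b)\bigr),\qquad\Phi_b=\re\bigl((z_b+\ep y_b)\cdot w_b\bigr)+\tfrac12z_b^2,\]
and $q=(\frac12-\alpha)|x^b|^2-\ep\alpha\,x^b\cdot Y^b$. Using \eqref{eq:motion}, \eqref{eq:alpha} and Euler's identity, we find there
\begin{align*}
\Dc_0={}&t^{\alpha\mu}M^b+\hbar\re(G\cdot p^b)-2\alpha t^{-2\alpha}q\\
&+w_b\cdot\bigl(1-\tfrac\mu2+\ep\re\nabla y_b\bigr)w_b-\ep\gamma\re(y_b\cdot w_b)+\ep E_b+O(|z^b|+t^{-\sigma}).
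\end{align*}
Here $G=\nabla q-\gamma Y^b_\ep$ is a linear combination of the fields $G_1,G_2,G_3$ of $X^b$. By \eqref{eq:Eb} and the Lipschitz bound, we can fix $\ep$, once and for all, so small that
\begin{equation}\label{eq:D0}
\Dc_0\ge t^{\alpha\mu}M^b+\hbar\re(G\cdot p^b)+\tfrac13w_b^2+\tfrac\ep2E_b-C(|z^b|+|z^b|^2+t^{-\sigma}).
\end{equation}

\begin{lemma}\label{l:positive}
For each point of type $b$ of $\overline{X^a}$, there are a neighbourhood and a regular $B^b\in\Bc^b$ such that, for $t$ large and $v$ supported where $z$ lies in this neighbourhood,
\[\la v,(\Dc_0+t^{\alpha\mu}[h^b,iB^b])v\ra+Ct^{\alpha\mu}\|hv\|^2+Ct^{-\sigma}\|v\|^2\ge c\,\Ec_b(v),\]
where
\[\Ec_b(v)=t^{\alpha\mu}\Nc^b(\bar P^bv)^2+\|w_bv\|^2+\||\nabla U_b(z_b)|v\|^2.\]
\end{lemma}
\proof Put $\bar v=\bar P^bv$. We apply \eqref{eq:mourre} for $b$, with $e=p_b^2/2$, and multiply it by $t^{\alpha\mu}$. We have
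\begin{gather*}
\|(h^b+p_b^2/2)v\|\le\|hv\|+Ct^{-\alpha\mu}\|v\|,\\
\tfrac12t^{\alpha\mu}\|p_b\bar v\|^2\le\|w_bv\|^2+\||z_b|\bar v\|^2.
\end{gather*}
The operators $\re(G\cdot p^b)P^b$ and $\la x^b\ra P^b$ are bounded. So, for any $\eta>0$,
\begin{align*}
\hbar|\la v,\re(G\cdot p^b)v\ra|&\le C\hbar\|\la x^b\ra\bar v\|\,\Nc^b(\bar v)+C\hbar\|v\|^2\\
&\le\eta\,t^{\alpha\mu}\Nc^b(\bar v)^2+C_\eta\||z^b|v\|^2+C_\eta\hbar\|v\|^2.
\end{align*}
Let $\kappa\le1/6$. By \eqref{eq:D0}, the left-hand side in the lemma is at least
\begin{multline}\label{eq:before}
ct^{\alpha\mu}\Nc^b(\bar v)^2+\tfrac16\|w_bv\|^2+\tfrac\ep2\la v,E_bv\ra\\
-\kappa\||z_b|\bar v\|^2-C\la v,(|z^b|+|z^b|^2)v\ra.
\end{multline}
The constants depend on $\kappa$, but they do not get worse when the neighbourhood shrinks.

Near a point at infinity, $E_b\ge c_2|z_b|^2$ with $c_2>0$, and $|\nabla U_b|\le C|z_b|$. We take $\kappa\le\ep c_2/8$ and then shrink the neighbourhood. The last two terms of \eqref{eq:before} are then absorbed by the third one.

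Near a finite point, $z_b$ is bounded and $E_b\ge c|\nabla U_b|^2$. Suppose that $|z^b|\le r\le1$ on the support of $v$. Since $\bar v=-P^bv$ for $|z^b|>r$, the decay of the eigenfunctions gives, for $t$ large,
\begin{gather}
\|\bar v\|^2\le Cr^\mu t^{\alpha\mu}\Nc^b(\bar v)^2+C_rt^{-1}\|v\|^2,\label{eq:vbar}\\
\la v,|z^b|v\ra\le2r\|\bar v\|^2+Ct^{-\alpha}\|v\|^2.\nonumber
\end{gather}
For $r$ small, the last two terms of \eqref{eq:before} are absorbed by the first one.\qed

\subsection{The propagation estimate.}

\proof[Proof of Proposition~\ref{p:prop}] Take a finite partition $1=\sum J_k(z)^2$, smooth and homogeneous at infinity, subordinate to the neighbourhoods of Lemma~\ref{l:positive}. We arrange that one of the $J_k$, called $J$, belongs to the neighbourhood of $z_0$ and equals $1$ near $z_0$. Let
\[B_t=\sum_kJ_kB^{b_k}J_k,\qquad\Phi=\Phi_0+\hbar B_t.\]
Derivatives of $J_k(z)$ in $x$ are $O(t^{-\alpha})$. So the IMS error for $\Dc_0$ is $O(\hbar^2)$ and, as forms on $\rH^1$,
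\[\bD(\hbar B_t)=t^{\alpha\mu}\sum_kJ_k[h^{b_k},iB^{b_k}]J_k+O(t^{2-3\alpha}).\]
Recall that $\alpha>2/3$. Lemma~\ref{l:positive} gives
\begin{equation}\label{eq:global}
\la u,(\bD\Phi-\mu t^{\alpha\mu}h)u\ra+Ct^{\alpha\mu}\|hu\|^2+Ct^{-\sigma}\|u\|^2\ge c\sum_k\Ec_{b_k}(J_ku).
\end{equation}

We now pass to the bounded observable $\arctan\Phi$. Up to a bounded term, $\Phi$ is a first order operator with a Lipschitz vector field, so it is self-adjoint. Let $\Lambda=1+p^2+x^2/t^2$. If $S$ is $\Lambda$, $h$ or $(t\hbar)^{-1}\bD\Phi$, then
\begin{equation}\label{eq:ad}
\|\ad^j_\Phi(S)\Lambda^{-1}\|\le C\hbar^j,\qquad j=0,1,2.
\end{equation}
To check this, we work on each $\supp J_k$, where $\Phi_0=\Phi^b+\Phi_b$. The commutators with $\Phi^b/\hbar=A^b+q/t$ are bounded as in Subsection~\ref{ss:conj}. Those with $\Phi_b/\hbar$ are bounded because $y_b$ is a symbol of order $1$. Those involving $B_t$ are bounded because the $B^{b_k}$ are regular. In particular $\|\Lambda e^{i\tau\Phi}\Lambda^{-1}\|\le e^{C\hbar|\tau|}$, and Lemma~\ref{l:arctan} applies for large $t$.

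Next we cut off large velocities. For $\tilde\chi\in C_c^\infty(]0;\infty[)$, viewed as a function of $|x|/t$, \eqref{eq:energy} gives $\|\tilde\chi\psi_t\|_{\rH^1}\le C_1\|\tilde\chi\psi_t\|+O(t^{-\mu})$, with $C_1$ independent of $\tilde\chi$. Suppose that $\tilde\chi$ is real and supported in $]C_1+1;\infty[$, and let $F'=\tilde\chi^2$. Since
\[\bD F(|x|/t)=\tilde\chi\bigl(\re(|x|^{-1}x\cdot p)-|x|/t\bigr)\tilde\chi,\]
we get $\int^\infty\|\tilde\chi\psi_t\|^2_{\rH^1}dt/t<\infty$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $[0;C_1+2]$, and $v_t=\chi(|x|/t)\psi_t$. Then $\|\Lambda v_t\|\le C$ and $\|hv_t\|\le Ct^{-\mu}$.

We differentiate the bounded function $\la v_t,\arctan(\Phi)v_t\ra$ with respect to $\log t$. The derivative of $\chi$ contributes $O(\|\tilde\chi\psi_t\|^2_{\rH^1}+\hbar)$, where $\tilde\chi=1$ on the support of $\chi'$ in $]0;\infty[$, because $[\tilde\chi,\Phi]=O(\hbar)$. The potential $W_t$ contributes at most $t\|[W_t,\Phi]\|=O(t^{\alpha\mu-\mu})$. Let $u_\pm=(\Phi\pm i)^{-1}v_t$. By Lemma~\ref{l:arctan} and \eqref{eq:ad}, the remaining term is
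\[\tfrac12\sum_\pm\la u_\pm,(\bD\Phi)u_\pm\ra+O(t\hbar^3).\]
The same lemma for $S=h$, and \eqref{eq:ad}, give
\[\sum_\pm\la u_\pm,hu_\pm\ra=O(t^{-\mu}+\hbar^2),\qquad\|hu_\pm\|=O(t^{-\mu}+\hbar).\]
Now $t\hbar^3=t^{\alpha\mu}\hbar^2=t^{4-6\alpha}$ is a negative power of $t$. Hence \eqref{eq:global} yields
\[\int^\infty\Ec_b(Ju_+)\,\frac{dt}t<\infty.\]

Let $v=Ju_+$. Then $w_bv\simeq0$ and $|\nabla U_b|v\simeq0$. By \eqref{eq:vbar}, $\bar P^bv\simeq0$. As $|x^b|\le t^\alpha$ on the support of $v$,
\[\|\Phi^bv\|\le Ct^{1-\alpha}\Nc^b(\bar P^bv)+C\|\bar P^bv\|+C\hbar,\]
so $\Phi^bv\simeq0$. Therefore $J\psi_t=J(\Phi+i)u_+\simeq(\frac12z_b^2+i)v$. We take the last vector as $f_t$.\qed

\section{Absence of expanding clusters.}\label{s:unstable}

Fix $b<a$ and a unit vector $\phi\in\ker h^b$. Let
\[\varphi_t=e^{i\lambda t}\la\phi,\psi_t\ra_{\rL^2(X^b)}\in\rL^2(X^a_b\times X_a).\]
In this section, we write $z,w,U,\Cc$ for $z_b,w_b,U_b,\Cc_b$, and we put $\zeta=x_a/t$ and $\xi=p_a$.

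We denote by $\op(g)$ the Weyl quantization of $g(t,z,w,\zeta,\xi)$, and by $|g|_K$ the supremum of the derivatives of $g$ of order $\le K$ in $(z,w,\zeta,\xi)$. The integer $K$ is large and depends only on $\dim X$. Since $1/t\le\hbar$, this is a semiclassical calculus with parameter $\hbar$. Its Poisson bracket is
\[\{f,g\}=\partial_wf\cdot\partial_zg-\partial_zf\cdot\partial_wg+t^{-\alpha\mu}(\partial_\xi f\cdot\partial_\zeta g-\partial_\zeta f\cdot\partial_\xi g).\]
We use the $\rL^2$ boundedness and composition theorems, and the Fefferman--Phong inequality: if $g\ge0$, then $\op(g)\ge-C\hbar^2|g|_K$ (cf.\ \cite[Sections 18.5 and 18.6]{ho}).

\begin{proposition}\label{p:unstable}
For all $g(z,w)$ in $C_c^\infty(Z^a_b\times X^a_b)$, we have $\op(g)\varphi_t\to0$ as $t\to\infty$.
\end{proposition}

\subsection{A limit measure.}

For $z$ in a compact subset of $Z^a_b$, the decay of $\phi$ gives
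\begin{equation}\label{eq:eff}
i\partial_t\varphi_t=\bigl(\tfrac12(p^a_b)^2+\tfrac12p_a^2+I^a_b+W_t|_{X_b}\bigr)\varphi_t+O(t^{-\alpha(1+\mu)})
\end{equation}
in $\rL^2$. Note that $\alpha(1+\mu)=2-\alpha>1$.

Let $\nu_t$ be the Husimi measure of $\varphi_t$ in the variables $(z,w)$. It is a positive measure of mass $\le1$, and $\nu_t(g)=\la\varphi_t,\op(g)\varphi_t\ra+O(\hbar|g|_K)$. Let
\[\Xc=w\cdot\partial_z-(\gamma w+\nabla U)\cdot\partial_w,\qquad m=(|w|^2+|\nabla U|^2)^{1/2}.\]
If $g(t,z,w)$ is supported in a fixed compact subset of $Z^a_b\times X^a_b$, then \eqref{eq:eff} implies
\begin{equation}\label{eq:transport}
t\frac d{dt}\la\varphi_t,\op(g)\varphi_t\ra=\nu_t(t\partial_tg+\Xc g)+O\bigl(t^{-\sigma}(|g|_K+|t\partial_tg|_K)\bigr).
\end{equation}
Here $W_t$ contributes $O(t^{1-\alpha-\mu}|g|_K)$, and $1-\alpha=\mu/(2+\mu)<\mu$.

A function $g\in C_c^\infty(Z^a_b\times X^a_b)$ that vanishes near $\Cc\times\{0\}$ can be written as $g_1\cdot w+g_2\cdot\nabla U$, with $g_1,g_2\in C_c^\infty$. By Proposition~\ref{p:prop} and a partition of unity, $\op(g)\varphi_t\simeq0$. Thus
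\begin{equation}\label{eq:away}
\int^\infty\nu_t(\Kc)\,\frac{dt}t<\infty\quad\text{for compact }\Kc\subset(Z^a_b\times X^a_b)\setminus(\Cc\times\{0\}).
\end{equation}
The next lemma prevents a slow drift along $\Cc$. It adapts the argument of {\L}ojasiewicz \cite{lo}, in the form given in \cite{hj} for damped systems.

\begin{lemma}\label{l:loj}
For every compact $\Kc\subset Z^a_b\times X^a_b$, we have $\int^\infty\nu_t(m\un_\Kc)\,dt/t<\infty$.
\end{lemma}
\proof The function $U$ is real analytic and $\Cc$ is compact. By {\L}ojasiewicz's inequality, there are $\theta\in]0;1/2]$ and a locally constant function $U_*$ near $\Cc$ such that $|U-U_*|^{1-\theta}\le C|\nabla U|$. For small $r>0$, the function $E=\frac12w^2+U-U_*+rw\cdot\nabla U$ satisfies
\[\Xc E\le-cm^2,\qquad|E|^{1-\theta}\le Cm\]
in a neighbourhood of $\Cc\times\{0\}$. Let $\chi\ge0$ be a cut-off supported there and equal to $1$ near $\Cc\times\{0\}$. With $\delta=t^{-\eta}$, we put
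\[g=\chi\int_0^E(s^2+\delta^2)^{(\theta-1)/2}ds.\]
This function is bounded and $t\partial_tg=O(\delta^\theta)$. Moreover
\[\Xc g\le-\frac{c\,\chi m^2}{m+\delta^{1-\theta}}+C|\Xc\chi|\le-c\chi m+C\delta^{1-\theta}+C|\Xc\chi|.\]
If $\eta>0$ is small, then $\la\varphi_t,\op(g)\varphi_t\ra$ is bounded and the error in \eqref{eq:transport} is a negative power of $t$. We integrate and use \eqref{eq:away}.\qed

\smallskip
For $g\in C_c^\infty(Z^a_b\times X^a_b)$, we have $|\Xc g|\le Cm$. So $\nu_t$ converges vaguely on $Z^a_b\times X^a_b$. By \eqref{eq:away}, the limit $\nu_\infty$ is supported in $\Cc\times\{0\}$. We have to show that $\nu_\infty$ vanishes near $(z_0,0)$, for each $z_0\in\Cc$.

\subsection{The centre-stable manifold.}

By homogeneity,
\[U''(z_0)z_0=-(2+\mu)\alpha(1-\alpha)z_0,\]
so $U''(z_0)$ has at least one negative eigenvalue. Write its negative eigenvalues as $-l_j(l_j+\gamma)$ with $l_j>0$, and choose orthonormal eigenvectors $e_j$. For the linearization of $\Xc$ at $(z_0,0)$, the coordinates
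\[u_j=e_j\cdot\bigl(w+(l_j+\gamma)(z-z_0)\bigr)\]
satisfy $u_j'=l_ju_j$. Here and below, the prime is the derivative in $\log t$ along the flow. All other eigenvalues have real part $\le0$.

We modify the Hamiltonian in \eqref{eq:eff} away from $z_0$. Let $U_2$ be the Taylor polynomial of order $2$ of $U$ at $z_0$. Let $\tilde U=U_2+\chi_0((z-z_0)/r)(U-U_2)$, where $\chi_0\in C_c^\infty$ equals $1$ near $0$. The second derivatives of $\tilde U-U_2$ are $O(r)$. Let $\iota\in C_c^\infty(X^a_b;X^a_b)$ be the identity near $z_0$, and
\[\tilde H(t)=\tfrac12(p^a_b)^2+\tfrac12p_a^2+t^{-\alpha\mu}\bigl(\tilde U(z)+\tfrac12\alpha(1-\alpha)z^2\bigr)+t^{-\mu}W\bigl(\zeta+t^{\alpha-1}\iota(z)\bigr).\]
Hamilton's equations for its symbol read
\begin{equation}\label{eq:flow}
\begin{aligned}
z'&=w,&\qquad w'&=-\gamma w-\nabla\tilde U(z)+O(t^{1-\alpha-\mu}),\\
\zeta'&=\xi-\zeta,&\xi'&=O(t^{-\mu}).
\end{aligned}
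\end{equation}

We use the global centre-stable manifold theorem (cf.\ \cite{va}). It concerns a linear vector field perturbed by a bounded field with bounded derivatives. If the Lipschitz constant of the perturbation is small enough, depending on $k$, then there is an invariant graph over the centre-stable subspace, given by a function with bounded derivatives of orders $0$ to $k$. Its Lipschitz constant tends to $0$ with that of the perturbation.

To put \eqref{eq:flow} in this form, we add the two decaying variables $t^{\alpha-1}$ and $t^{(1-\alpha-\mu)/2}$, and truncate them at size $r$ in the nonlinear terms. The Lipschitz constant is then $O(r)$. For $r$ small and $t$ large, we get an invariant graph $u=\Psi(t,\cdot)$ over the complementary linear coordinates, which include $\zeta$ and $\xi$. Let $\Gamma=u-\Psi$. By invariance of the graph, $\Gamma'=\mathsf M\Gamma$, where the matrix function $\mathsf M$ has bounded derivatives and is uniformly close to $\operatorname{diag}(l_j)$. We fix $r$ so small that, everywhere,
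\begin{equation}\label{eq:Gamma}
(|\Gamma|^2)'\ge c|\Gamma|^2,\qquad e_1\cdot\partial_z\Gamma_1\ge\gamma.
\end{equation}

Let $\chi(z,w)\in C_c^\infty$ be real, equal to $1$ near $(z_0,0)$, and supported in the interior of the region where nothing was modified. Let $\Sigma$ be the set of $(z,0,\zeta,\xi)$ with $z\in\Cc$ and $(z,0)\in\supp\chi$. Then
\begin{equation}\label{eq:Sigma}
\sup_\Sigma|\Gamma(t,\cdot)|\to0\qquad\text{as }t\to\infty.
\end{equation}
Indeed, follow \eqref{eq:flow} from a point of $\Sigma$ at time $t$ up to time $e^st$, with $s$ fixed. The point $(z,w)$ moves by $o(1)$, uniformly. So the final value of $|\Gamma|$ is bounded by a constant independent of $s$, if $t$ is large. By \eqref{eq:Gamma}, the initial value is at most $Ce^{-cs}$.

\subsection{The uncertainty principle.}

\proof[Proof of Proposition~\ref{p:unstable}] Let $v_t=\op(\chi)\varphi_t$. By \eqref{eq:eff},
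\begin{equation}\label{eq:v}
t(\partial_t+i\tilde H(t))v_t=\op(\Xc\chi)\varphi_t+O(t^{-\sigma}).
\end{equation}
If $g_t$ are real symbols with $|g_t|_K$ bounded and $\liminf_t\inf_\Sigma g_t\ge s$, then
\begin{equation}\label{eq:garding}
\liminf_{t\to\infty}\la v_t,\op(g_t)v_t\ra\ge s\,\nu_\infty(\chi^2).
\end{equation}
Indeed, given $\eta>0$, there is $g_0(z,w)\in C_c^\infty(Z^a_b\times X^a_b)$, vanishing near $\Cc\times\{0\}$, such that $\chi^2(g_t-s+\eta)+g_0\ge0$ for large $t$.

\emph{Step 1. The state lies within $O(\hbar)$ of the manifold $\Gamma=0$.} Let $n=|\Gamma|^2/(1+|\Gamma|^2)$. Both $n$ and $n'$ are non-negative, with $|n|_{K+2}$ and $|n'|_K$ bounded. The symbol of $\hbar t\tilde H(t)$ is a polynomial of degree $2$ plus a function that is bounded in $C_b^\infty$. With $\tilde\bD=t(\partial_t+i[\tilde H(t),\cdot\,])$, we thus have $\tilde\bD\op(n)=\op(n')+O(\hbar^2)$. By the Fefferman--Phong inequality, the operator $\hat n=\op(n)+C_0\hbar^2$ satisfies, for $C_0$ large,
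\[\hat n\ge0,\qquad\tilde\bD\hat n\ge-C\hbar^2.\]
Let $L\ge1$, let $T$ be large, and put $\delta=LT^{-\gamma}$. For $t\ge T$, we have $\hbar\le\delta$, and we define $R_t=\delta^2(\hat n+\delta^2)^{-1}$. Then $0\le R_t\le1$ and
\begin{equation}\label{eq:DR}
\tilde\bD(1-R_t)=\delta^{-2}R_t(\tilde\bD\hat n)R_t\ge-C\hbar^2/\delta^2.
\end{equation}
If $k$ is a real symbol with $k^2\le Cn$ and $|k|_K$ bounded, then $\op(k)^2=\op(k^2)+O(\hbar^2)\le C(\hat n+\hbar^2)$. So
\begin{equation}\label{eq:kR}
\|\op(k)R_t\|\le C\delta.
\end{equation}
Since $|\nabla n|^2\le Cn$, this applies to $k=\{n,g\}$. It gives
\begin{equation}\label{eq:commR}
\|[R_t,\op(g)]\|\le C|g|_{K+1}\,\hbar/\delta.
\end{equation}

We estimate the contribution of the source in \eqref{eq:v}. Let $\tau=(\hbar/\delta)^\eta$, and write $\Xc\chi=k_1k_2$ with $k_1=((\Xc\chi)^2+\tau^2)^{1/4}$. Then $k_2^2\le k_1^2\le|\Xc\chi|+\tau$, and $|k_j|_{K+1}$ is bounded by a fixed power of $1/\tau$. We move $\op(k_1)$ across $(1-R_t)\op(\chi)$ by means of \eqref{eq:commR}. For $\eta>0$ small and fixed, we get
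\begin{align*}
|\la\op(\Xc\chi)\varphi_t,(1-R_t)v_t\ra|&\le C\|\op(k_1)\varphi_t\|\,\|\op(k_2)\varphi_t\|+C\tau\\
&\le C\nu_t(|\Xc\chi|)+C\tau.
\end{align*}
Together with \eqref{eq:DR}, this gives
\[t\frac d{dt}\la v_t,(1-R_t)v_t\ra\ge-C\bigl(\nu_t(|\Xc\chi|)+(\hbar/\delta)^\eta+t^{-\sigma}\bigr),\]
with $C$ independent of $L$ and $T$. As $t\to\infty$, we have $\la v_t,(1-R_t)v_t\ra\le\delta^{-2}\la v_t,\hat nv_t\ra\to0$, by \eqref{eq:Sigma} and by \eqref{eq:garding} for $g_t=-n$. We integrate from $T$ to $\infty$ and use Lemma~\ref{l:loj}. Since $(1-R_T)^2\le1-R_T$, we obtain
\begin{equation}\label{eq:squeeze}
\limsup_{T\to\infty}\|v_T-R_Tv_T\|^2\le CL^{-\eta}.
\end{equation}

\emph{Step 2. A conjugate variable.} For $s>0$, let
\[g=s\arctan(e_1\cdot w/s),\qquad k=\Gamma_1(1+|\Gamma|^2)^{-1/2}.\]
Then $|g|\le2s$, $k^2\le n$, and $|\{g,k\}|\le C$ with $C$ independent of $s$. By \eqref{eq:Gamma} and \eqref{eq:Sigma}, $\{g,k\}\ge\gamma-o(1)$ on $\Sigma$. At time $T$, \eqref{eq:kR} gives
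\[|\la R_Tv_T,\op(\{g,k\})R_Tv_T\ra|\le\frac2\hbar\|\op(g)\|\,\|\op(k)R_Tv_T\|+o(1)\le CsL+o(1).\]
By \eqref{eq:garding} and \eqref{eq:squeeze}, it follows that
\[\gamma\,\nu_\infty(\chi^2)\le CsL+CL^{-\eta/2}.\]
We let $s\to0$ and then $L\to\infty$. So $\nu_\infty=0$, which proves the proposition.\qed

\section{Asymptotic completeness.}\label{s:proof}

We need one more known fact, which is proved in Appendix~\ref{app:size}.

\begin{proposition}\label{p:size}(cf.\ \cite{de})
If $\psi_t=\Uc(t)\psi$ satisfies \eqref{eq:thr}, then
\[\lim_{R\to\infty}\limsup_{t\to\infty}\|\un_{\{|x^a|\ge Rt^\alpha\}}\psi_t\|=0.\]
\end{proposition}

\proof[Proof of Theorem~\ref{th:main}] Let $\hat f\in C_c^\infty(Z_a)$. Up to a rapidly decaying error, $e^{-iS_a}f$ is supported where $x_a/t$ lies in a compact subset of $Z_a$. Moreover $(x_a-\nabla S_a)e^{-iS_a}f=e^{-iS_a}x_af$. By Theorem~\ref{th:mourre}, $\phi\in\rH^2_\infty$. Hence
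\[\|(i\partial_t-H)(\phi\otimes e^{-i\lambda t-iS_a}f)\|=O(t^{-1-\sigma}),\]
and Cook's method gives the isometries \eqref{eq:wave}. The range of $\Omega_{a,\phi}$ lies in that of $\un_{Z_a}(\mathsf v^+)$. So these ranges are mutually orthogonal and lie in the continuous subspace.

By Theorem~\ref{th:der}(1), it remains to show that a vector $\psi=\un_\Theta(\mathsf v^+)\psi$, with $a<a_{\max}$ and $\Theta\subset Z_a$ compact, lies in their closed span. Let $\psi_t=\Uc(t)\psi^\lambda$ be as in Theorem~\ref{th:der}(2), and let $z=t^{-\alpha}x^a$. Call a family of vectors \emph{negligible} if it is the sum of a family that tends to $0$ and a family that is $\simeq0$.

Let $z_0\in Z^a_b$ with $b<a$, and take $J$ from Proposition~\ref{p:prop}. Let $\theta\in C_c^\infty(X^a_b)$ equal $1$ near $0$. By this proposition and the decay of the eigenfunctions,
\[J(z)\psi_t\simeq\theta(w_b)P^bJ(z)\psi_t\simeq\op\bigl(\theta(w_b)J(z_b)\bigr)P^b\psi_t.\]
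Since $P^b$ has finite rank, Proposition~\ref{p:unstable} shows that $J(z)\psi_t$ is negligible. So is $J(z)\bar P^a\psi_t$, because $J$ vanishes near $0$. For $z_0=0$, we have $b=a$, and Proposition~\ref{p:prop} gives $J(z)\bar P^a\psi_t\simeq0$ directly.

By compactness, $\un_{\{|z|\le R\}}\bar P^a\psi_t$ is negligible for every $R$. With Proposition~\ref{p:size}, we get $\liminf\|\bar P^a\psi_t\|=0$. On the other hand,
\[\|(W_t(x)-W_t(x_a))P^a\|\le Ct^{-1-\mu}.\]
So $e^{i\lambda t}\Uc_0(t)^*P^a\psi_t$ converges, where $\Uc_0$ is as in Proposition~\ref{p:onebody} for $W|_{X_a}$. In particular $\|P^a\psi_t\|$ converges, and therefore $\bar P^a\psi_t\to0$.

We apply Proposition~\ref{p:onebody} and sum over $\lambda$. We find $f_\phi\in\rL^2(X_a)$, indexed by the eigenbasis of $H^a$, with $\sum\|f_\phi\|^2=\|\psi\|^2$ and
\[e^{-itH}\psi-\sum_\phi\phi\otimes e^{-i\lambda_\phi t-iS^W(t,p_a)}f_\phi\to0.\]
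Comparing asymptotic velocities, we see that the $\hat f_\phi$ are supported in $\Theta$, where $S^W=S_a$. Thus $\psi=\sum_\phi\Omega_{a,\phi}f_\phi$.\qed

\appendix
\section{The size of a cluster.}\label{app:size}

We prove Proposition~\ref{p:size} by Derezi\'nski's convexity argument \cite{de}. We use the notation of Section~\ref{s:prop}, with $\|\psi\|=1$, and we put $D=\partial_t+i[H(t),\cdot\,]$.

Yafaev \cite{ya1} constructed a convex function on $X^a$, homogeneous of degree $1$, smooth and positive outside $0$, that depends only on $x_b$ in a conic neighbourhood of $X^a_b\setminus\{0\}$, for each $b$. We compose it with a convex non-decreasing function that is constant near $0$ and equal to the identity near $+\infty$. We get a smooth convex function $r$ such that $r-z\cdot\nabla r\in C_c^\infty$, and $\nabla r(z)\in X_\ell$ if $|z^\ell|\le c$. By \eqref{eq:motion},
\[t^{2-\alpha}D^2\bigl(t^\alpha r(z)\bigr)=w\cdot r''(z)w+O(1)\ge-C.\]
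Let $\varrho_t=t^\alpha(r(z)-C_0)$ and $b_t=D\varrho_t$. For $C_0$ large, we have $Db_t\ge0$.

Let $L\ge1$ and let $T<T_1$ be large. Consider the two observables
\begin{align*}
\Psi_t&=T^{-\alpha}(tb_t-\varrho_t)+L,&&1\le t\le T,\\
\Psi_t&=T^{1-\alpha}T_1^{-1}\bigl(\varrho_t+(T_1-t)b_t\bigr)-L,&&T\le t\le T_1.
\end{align*}
Both satisfy $D\Psi_t\ge0$. Let $\eta_t=T^{-\alpha}t^{1-\alpha}$ in the first case and $\eta_t=T^{1-\alpha}t^{-\alpha}$ in the second. Then $\Psi_t/\eta_t$ is a first order operator whose coefficients have derivatives $O(t^{\alpha(1-|\beta|)})$, for $|\beta|\ge1$. With $\Lambda=1+p^2$, it follows that
\[\|[\Lambda,\Psi_t]\Lambda^{-1}\|\le C\eta_t\le CT^{-\gamma},\qquad\|\ad^j_{\Psi_t}(D\Psi_t)\Lambda^{-1}\|\le C\eta_t^{j+1}.\]
By Lemma~\ref{l:arctan} and \eqref{eq:energy}, the derivative of $\la\psi_t,\arctan(\Psi_t)\psi_t\ra$ is at least $-C\eta_t^3$. The integral of $\eta_t^3$ is $O(T^{4-6\alpha})=o(1)$.

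In the first case, the expectation at $t=1$ tends to $\arctan L$ as $T\to\infty$. In the second case, we let $T_1\to\infty$. The expectation at $t=T_1$ tends to $-\arctan L$, by \eqref{eq:thr}, and $\Psi_T$ tends to $T^{1-\alpha}b_T-L$ in the strong resolvent sense. Put
\[O_1=T^{1-\alpha}b_T-L,\qquad O_2=T^{-\alpha}\varrho_T-T^{1-\alpha}b_T-L,\qquad O_3=2L+4-T^{-\alpha}\varrho_T.\]
Since $\pi/2-\arctan L\le1/L$, we have shown that
\begin{equation}\label{eq:O}
\limsup_{T\to\infty}\|\un_{[0;\infty[}(O_j)\psi_T\|^2\le1/L,\qquad j=1,2.
\end{equation}

The $O_j$ have sum $4$, and their mutual commutators are $O(T^{-\gamma})$ in norm. Take a smooth $f$ with values in $[0;1]$, equal to $1$ on $]-\infty;0]$ and to $0$ on $[1/2;\infty[$. Take a smooth $k\ge0$ that vanishes on $]-\infty;1/2]$, with $k(s)=s$ for $s\ge1$. Let $\Pi=f(O_1)f(O_2)f(O_3)$. As $kf=0$, we have $\|k(O_j)\Pi\|=O(T^{-\gamma})$. As $O_j\le1+k(O_j)$, we get $4\Pi^*\Pi\le3\Pi^*\Pi+O(T^{-\gamma})$, so $\|\Pi\|\to0$. Applying $\Pi^*$ to $\psi_T$ and using \eqref{eq:O}, we find
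\[\limsup_{T\to\infty}\|f(O_3)\psi_T\|\le2L^{-1/2}.\]
Since $f(O_3)=1$ where $r(z)\ge C_0+2L+4$, the proposition follows.\qed

\begin{thebibliography}{xxxx}

\bibitem[De]{de} J.\ Derezi\'nski: {\em Asymptotic completeness of long-range $N$-body quantum systems.} Ann.\ of Math.\ 138 (1993), 427--476.

\bibitem[DG]{dg} J.\ Derezi\'nski, C.\ G\'erard: {\em Scattering theory of classical and quantum $N$-particle systems.} Springer, 1997.

\bibitem[En]{en} V.\ Enss: {\em Long-range scattering of two- and three-body quantum systems.} Journ\'ees \'Equations aux d\'eriv\'ees partielles (1989), 1--31.

\bibitem[FS]{fs} S.\ Fournais, E.\ Skibsted: {\em Zero energy asymptotics of the resolvent for a class of slowly decaying potentials.} Math.\ Z.\ 248 (2004), 593--633.

\bibitem[FH1]{fh1} R.\ Froese, I.\ Herbst: {\em A new proof of the Mourre estimate.} Duke Math.\ J.\ 49 (1982), 1075--1085.

\bibitem[FH2]{fh2} R.\ Froese, I.\ Herbst: {\em Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators.} Comm.\ Math.\ Phys.\ 87 (1982), 429--447.

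\bibitem[G\'e1]{ge1} C.\ G\'erard: {\em Asymptotic completeness for $3$-particle long-range systems.} Invent.\ Math.\ 114 (1993), 333--397.

\bibitem[G\'e2]{ge2} C.\ G\'erard: {\em A proof of the abstract limiting absorption principle by energy estimates.} J.\ Funct.\ Anal.\ 254 (2008), 2707--2724.

\bibitem[GJ]{gj} S.\ Gol\'enia, Th.\ Jecko: {\em Weighted Mourre's commutator theory, application to Schr\"odinger operators with oscillating potential.} J.\ Operator Theory 70 (2013), 109--144.

\bibitem[Gr]{gr} G.M.\ Graf: {\em Asymptotic completeness for $N$-body short-range quantum systems: a new proof.} Comm.\ Math.\ Phys.\ 132 (1990), 73--101.

\bibitem[HJ]{hj} A.\ Haraux, M.A.\ Jendoubi: {\em Convergence of solutions of second-order gradient-like systems with analytic nonlinearities.} J.\ Differential Equations 144 (1998), 313--320.

\bibitem[HS]{hs} I.\ Herbst, E.\ Skibsted: {\em Absence of quantum states corresponding to unstable classical channels.} Ann.\ Henri Poincar\'e 9 (2008), 509--552.

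\bibitem[H\"o]{ho} L.\ H\"ormander: {\em The analysis of linear partial differential operators III.} Springer, 1985.

\bibitem[Ki]{ki} H.\ Kitada: {\em Wave operators and similarity for long range $N$-body Schr\"odinger operators.} arXiv:1511.05137.

\bibitem[{\L}o]{lo} S.\ {\L}ojasiewicz: {\em Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels.} In: Les \'equations aux d\'eriv\'ees partielles, CNRS, Paris, 1963, 87--89.

\bibitem[McG]{mg} R.\ McGehee: {\em Triple collision in the collinear three-body problem.} Invent.\ Math.\ 27 (1974), 191--227.

\bibitem[Mo]{mo} E.\ Mourre: {\em Absence of singular continuous spectrum for certain self-adjoint operators.} Comm.\ Math.\ Phys.\ 78 (1981), 391--408.

\bibitem[Na]{na} S.\ Nakamura: {\em Low energy asymptotics for Schr\"odinger operators with slowly decreasing potentials.} Comm.\ Math.\ Phys.\ 161 (1994), 63--76.

\bibitem[SS]{ss} I.M.\ Sigal, A.\ Soffer: {\em The $N$-particle scattering problem: asymptotic completeness for short-range systems.} Ann.\ of Math.\ 126 (1987), 35--108.

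\bibitem[Sk1]{sk1} E.\ Skibsted: {\em Long-range scattering of three-body quantum systems: asymptotic completeness.} Invent.\ Math.\ 151 (2003), 65--99.

\bibitem[Sk2]{sk2} E.\ Skibsted: {\em Long-range scattering of three-body quantum systems, II.} Ann.\ Henri Poincar\'e 4 (2003), 1--25.

\bibitem[Sk3]{sk3} E.\ Skibsted: {\em Green functions and completeness; the $3$-body problem revisited.} arXiv:2205.15028.

\bibitem[SW]{sw} E.\ Skibsted, X.P.\ Wang: {\em Spectral analysis of $N$-body Schr\"odinger operators at two-cluster thresholds.} arXiv:2304.11904.

\bibitem[So]{so} A.\ Soffer: {\em A new paradigm for scattering theory of linear and nonlinear waves: review and open problem.} arXiv:2408.14269.

\bibitem[Va]{va} A.\ Vanderbauwhede: {\em Centre manifolds, normal forms and elementary bifurcations.} Dynamics Reported 2 (1989), 89--169.

\bibitem[Wa]{wa} X.P.\ Wang: {\em On the three-body long-range scattering problems.} Lett.\ Math.\ Phys.\ 25 (1992), 267--276.

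\bibitem[Ya1]{ya1} D.\ Yafaev: {\em Radiation conditions and scattering theory for $N$-particle Hamiltonians.} Comm.\ Math.\ Phys.\ 154 (1993), 523--554.

\bibitem[Ya2]{ya2} D.\ Yafaev: {\em New channels of scattering for three-body quantum systems with long-range potentials.} Duke Math.\ J.\ 82 (1996), 553--584.

\end{thebibliography}
\end{document}
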